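\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathcal M}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[White noise and the cubic NLS]{Invariance of white noise for the cubic nonlinear Schr\"odinger equation on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a global flow for the renormalised cubic nonlinear Schr\"odinger equation on the circle with white noise initial data, and we prove that it preserves white noise. This holds for both signs of the nonlinearity and for every variance. The solutions are continuous in time with values in $H^s(\T)$, $s<-\frac12$. They are limits in probability of $L^2$ solutions with regularised data, and they are characterised uniquely through the Lax pair. White noise lies outside every subcritical Sobolev, Fourier--Lebesgue and modulation space. To reach it, we replace the infinite iteration of differentiation by parts by one exact identity for Floquet solutions, which we average in the spectral parameter.
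\end{abstract}

\maketitle

\section{introduction and main results}

We study the Cauchy problem
\begin{equation}\label{nls}
\begin{cases} iu_t+u_{xx}=2\lambda\Big(|u|^2-2\displaystyle\int_\T|u|^2dx\Big)u, & (t,x)\in\R\times\T,\\ u(0,x)=u_0(x), & x\in\T,\end{cases}
\end{equation}
where $\T=\R/\Z$ and $\lambda=\pm1$. It is globally wellposed in $L^2(\T)$ by \cite{B1}. In that space, multiplication by $\exp(-4i\lambda t\|u_0\|_2^2)$ turns it into the usual cubic NLS. Below $L^2$ the subtraction of the mass is necessary \cite{GO}.

A long line of work asks how large a class of data the one dimensional cubic NLS can evolve. Chaichenets, Hundertmark, Kunstmann and Pattakos \cite{CHKP} used the differentiation by parts technique of \cite{BIT,GKO} to construct solutions in modulation spaces $M^s_{p,q}(\R)$ with $s\ge0$, $q\le2$ and a restricted range of $p$. Global wellposedness is now known in $M_{2,q}(\R)$ for $2\le q<\infty$ \cite{OW}, in $H^s(\R)$ for $s>-\frac12$ \cite{HKV}, and for classes of bounded data \cite{Kl,KWXZ}. For a periodic distribution the $M^s_{\infty,q}$ norm is equivalent to $\|\langle n\rangle^s\hat u(n)\|_{l^q}$. Problem \eqref{nls} is wellposed for such data when $s=0$ and $q<\infty$ \cite{Ch,GH,OW}, and the scaling critical line is $s=-1/q$.

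The natural datum at the end of this scale is white noise,
\begin{equation}\label{wn}
\zeta(x)=\sigma\sum_{n\in2\pi\Z}g_ne^{inx}.
\end{equation}
Here $\sigma>0$, and the $g_n$ are independent standard complex Gaussians, $\E|g_n|^2=1$. Almost surely $\zeta$ has finite $M^s_{\infty,q}$ norm exactly when $s<-1/q$. It is also critical for the probabilistic scaling of \cite{DNY}. Its law $\mu$ has the formal density $\exp(-\sigma^{-2}\|u\|_2^2)$, so conservation of mass suggests that $\mu$ is invariant.

To our knowledge, the construction of a flow with this property has remained open. Colliander and Oh \cite{CO} treated smoother Gaussian data, locally in time down to regularity $-\frac13$ and globally down to $-\frac1{12}$. Oh, Quastel and Valk\'o \cite{OQV} showed that white noise is a weak limit of invariant measures, without constructing limiting dynamics. Invariance is known for KdV \cite{QV,KMV}, and for the cubic NLS with fourth order dispersion \cite{OTW}. We prove it for \eqref{nls}.

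We regularise the data as suggested by the measures of \cite{OQV}. Put
\[
\zeta_N=(1-N^{-2}\partial_x^2)^{-1/2}\zeta,\qquad N\in\mathbb N .
\]
Almost surely $\zeta_N\in L^2(\T)$. We write $\mu_N$ for its law and $u_N$ for the global solution of \eqref{nls} with $u_N(0)=\zeta_N$.

\begin{theorem}\label{th1}
Let $\lambda=\pm1$, $\sigma>0$ and $s<-\frac12$. There is a Borel map $u_0\mapsto(\Phi_tu_0)_{t\in\R}$ from $H^s(\T)$ to $C(\R,H^s(\T))$ with the following properties.
\begin{itemize}
\item For every $t_*>0$, $\sup_{|t|\le t_*}\|u_N(t)-\Phi_t\zeta\|_{H^s}\to0$ in probability as $N\to\infty$.
\item For every $t\in\R$, $\Phi_t\zeta$ has law $\mu$.
\item $\Phi_0=\mathrm{id}$ and, for all $t,t'\in\R$, $\Phi_{t+t'}=\Phi_t\circ\Phi_{t'}$, $\mu$-almost everywhere.
\end{itemize}
\end{theorem}

\begin{remark}
As in \cite{HKV,QV}, a rough solution is here a limit of regular solutions. We do not claim that its nonlinearity exists in the extended sense of \cite{Ch,CHKP}. The special form of $\zeta_N$ is needed for Lemma \ref{inv}, and we do not prove convergence for other regularisations, such as sharp Fourier truncation.
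\end{remark}

Our second theorem identifies $\Phi_t$ without reference to the solutions $u_N$. For $u\in L^2(\T)$ and $z\in\C$ consider the Zakharov--Shabat system \cite{ZS}
\begin{equation}\label{zs}
\psi_x=\begin{pmatrix}z/2&u\\ v&-z/2\end{pmatrix}\psi,\qquad v:=\lambda\bar u .
\end{equation}
Let $T(y,x;z;u)$ be its transfer matrix, so that $\psi(y)=T(y,x)\psi(x)$. Let $\M_x(z;u)=T(x+1,x;z;u)$ be the monodromy matrix. For white noise these matrices are defined by reading \eqref{zs} as a Stratonovich equation; Lemma \ref{wz} gives a direct construction. We set
\[
\Sigma_\gamma=\{z:\Re z\ge\gamma|z|\}\quad(0<\gamma<1),\qquad P_\infty=\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad S=\begin{pmatrix}0&1\\\lambda&0\end{pmatrix}.
\]
A limit \emph{in sectors} means a limit as $z\to\infty$ in each $\Sigma_\gamma$.

\begin{definition}
An entire function $\M:\C\to SL_2(\C)$ is admissible if, in sectors, it has an eigenvalue $e^{k(z)}$ with $k(z)-z/2\to\lambda\sigma^2/2$, whose spectral projection satisfies $P(z)\to P_\infty$.
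\end{definition}

\begin{definition}
Let $\M$ be admissible and $t\in\R$. A $t$-propagator for $\M$ is an entire function $\Psi:\C\to SL_2(\C)$ of finite order such that
\begin{itemize}
\item $\Psi(-\bar z)=S\overline{\Psi(z)}S^{-1}$,
\item $\Psi P\Psi^{-1}\to P_\infty$ and $e^{-2ik^2t}\Psi P\to P_\infty$ in sectors.
\end{itemize}
\end{definition}

\begin{theorem}\label{th2}
Fix $t\in\R$. For every $x$, almost surely $\M_x(\cdot\,;\zeta)$ is admissible and has exactly one $t$-propagator $\Psi_x$. Let $w$ be a random distribution with law $\mu$, defined on the same probability space as $\zeta$. Then $w=\Phi_t\zeta$ almost surely if and only if, for all $x\le y\le x+1$,
\begin{equation}\label{link}
T(y,x;\cdot\,;w)=\Psi_y\,T(y,x;\cdot\,;\zeta)\,\Psi_x^{-1}\quad\text{almost surely.}
\end{equation}
In particular, $\Phi_t$ conserves the discriminant $\operatorname{tr}\M_0(z)$.
\end{theorem}

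The proofs rest on estimates, uniform in $N$, for the time propagator of the Lax pair. Its generator contains $|u|^2$, which has no meaning for white noise. This term drops out of the equations for $|\psi_1|^2$ and $|\psi_2|^2$. The size of the propagator is therefore controlled by functionals of $u_N(t)$ at single times, where the law of $u_N(t)$ is almost Gaussian. The main difficulty is its phase, for which the relevant functional is bounded but not small. We gain a power of $|z|$ by averaging that functional against harmonic measure in $z$, and we recover the phase as a harmonic conjugate. Liouville's theorem then shows that all limit points of the propagators coincide.

The last step is modelled on the classical uniqueness argument for Baker--Akhiezer functions \cite{Kr}. Local conservation laws that depend on a spectral parameter are central to \cite{HKV,KMV,Kl}. The use of an invariant measure to propagate bounds is due to Bourgain \cite{B2}.

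Section \ref{prel} collects the probabilistic tools. Section \ref{first} constructs the propagator and bounds its growth, and Section \ref{floq} finds its asymptotics in sectors. Theorems \ref{th1} and \ref{th2} are proved in Sections \ref{exist} and \ref{uniq}.

\section{Preliminaries}\label{prel}

We write $z=\kappa+i\xi$. Frequencies run over $2\pi\Z$, and $\hat u(n)=\int_0^1ue^{-inx}dx$. Matrices carry the operator norm, so that $\|G^{-1}\|=\|G\|\ge1$ on $SL_2(\C)$. We fix $t_*$ and take $N\ge t_*$ large. Constants may depend on $\sigma$, $t_*$, $\gamma$ and the exponent $p<\infty$ of a moment, but never on $N$. The symbol $O(r^{-\infty})$ means $O(r^{-q})$ for every $q$. We use hypercontractivity in the following form: for polynomials of bounded degree in Gaussian variables, every $L^p$ norm is bounded by a constant times the $L^2$ norm.

We have $\E\,\zeta_N(x)\zeta_{N'}(y)=0$ and $\E\,\zeta_N(x)\overline{\zeta_{N'}(y)}=C_{N,N'}(x-y)$, where
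\[
C_{N,N'}(x)=\sigma^2\sum_n\langle n/N\rangle^{-1}\langle n/N'\rangle^{-1}e^{inx}.
\]
The function $\langle\cdot\rangle^{-1}$ is a positive mixture of centred Gaussians. Hence $C_{N,N'}$ is even and nonnegative. It has integral $\sigma^2$ over $\T$ and concentrates at $0$ as $N,N'\to\infty$. The function $C_N:=C_{N,N}$ satisfies $C_N\lesssim N$.

An \emph{iterated integral of order $l$} on an interval $I$, $|I|\le1$, is an expression
\[
\mathcal I(u)=\int_{x_1<\dots<x_l,\ x_i\in I}h(x_1,\dots,x_l)\,w_1(x_1)\cdots w_l(x_l)\,dx,\qquad w_i\in\{u,\bar u\},
\]
with a bounded deterministic kernel $h$.

\begin{lemma}\label{iter}
$\|\mathcal I\|_{L^p(\mu_N)}\le\|h\|_\infty(C_p|I|)^{l/2}/\sqrt{l!}$.
\end{lemma}
\begin{proof}
Let $p$ be even and $\|h\|_\infty=1$. Let $G$ be the real centred Gaussian process with covariance $C_N$. Expand $\E|\mathcal I|^p$ by Wick's formula and take absolute values inside the integrals. Since $C_N\ge0$, the result is at most the corresponding moment with $h=1$ and all $w_i=G$. That moment is $\E((\int_IG)^l/l!)^p$. The variance of $\int_IG$ is at most $\sigma^2|I|$, so $\|\mathcal I\|_{L^p}\le(pl\sigma^2|I|)^{l/2}/l!$.
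\end{proof}

A product of two iterated integrals of orders $l,l'$ on the same interval is a sum of at most $2^{l+l'}$ iterated integrals of order $l+l'$. Picard iteration in \eqref{zs} gives $T(y,x)=\sum_{l\ge0}T^{(l)}(y,x)$. The entries of $T^{(l)}$ are iterated integrals of order $l$ on $[x,y]$, with continuous kernels bounded by $e^{|z|(y-x)/2}$. The even terms are diagonal and the odd terms are off-diagonal.

To recover $u$ from its transfer matrices we use the sums
\[
R_{L,n}(u)=\sum_{j=0}^{L-1}e^{-inj/L}\,T_{12}\Big(\frac{j+1}L,\frac jL;0;u\Big).
\]

\begin{lemma}\label{wz}
For $x\le y\le x+1$ the functions $T(y,x;\cdot\,;\zeta_N)$ converge in probability, locally uniformly on $\C$. The limit defines $T(y,x;\cdot\,;u)$ for $\mu$-almost every $u$. Moreover
\begin{equation}\label{rec}
\|\hat u(n)-R_{L,n}(u)\|_{L^p(\mu_N)}\lesssim\langle n\rangle L^{-1/2},
\end{equation}
and the same bound holds with $\mu$ in place of $\mu_N$.
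\end{lemma}
\begin{proof}
The first claim is a Wong--Zakai theorem. Let $\mathcal I$ be an entry of $T^{(l)}$. By Wick's formula, $\E\,\mathcal I(\zeta_N)\overline{\mathcal I(\zeta_{N'})}$ is a finite sum over pairings of $2l$ variables. Each term is the integral of a function $H$ against one factor $C_N$, $C_{N'}$ or $C_{N,N'}$ for each pair. Here $H$ is a continuous function times the indicator of a product of two simplices.

Write each pair as $(x_a,x_a+h_a)$ modulo $1$. For almost every choice of the $x_a$, the function $H$ has a limit as all $h_a\to0$ with prescribed signs. Each sign carries half of the mass of the corresponding covariance. By dominated convergence the expectation has a limit as $N,N'\to\infty$. Thus $\mathcal I(\zeta_N)$ is Cauchy in $L^2(\PP)$. Lemma \ref{iter} allows us to sum in $l$, and Cauchy's formula gives local uniformity in $z$.

On an interval of length $1/L$, Lemma \ref{iter} shows that $T_{12}-\int u$ is $O(L^{-3/2})$ in $L^p(\mu_N)$ when $z=0$. Replacing $e^{-inx}$ by its step function approximation in $\hat u(n)$ costs $O(|n|/L)$, again by Lemma \ref{iter}. This proves \eqref{rec}. Fatou's lemma gives the bound for $\mu$.
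\end{proof}

We need two results of Bourgain on the flow $\mathcal S_t$ of \eqref{nls}. First, by \cite{B1}, solutions depend continuously on their data in $C([-t_*,t_*],L^2)$, and smooth data give smooth solutions. Also $\|\mathcal S_tu\|_{H^{1/3}}\lesssim\|u\|_{H^{1/3}}$ for $|t|\le c(1+\|u\|_{H^{1/3}})^{-C}$.

Second, let $V(u)=\sigma^{-2}N^{-2}\int_\T|u|^4$. For every $R$, the Gibbs measure $\mathbf 1_{\{\|u\|_2\le R\}}e^{-\lambda V}d\mu_N$ is finite \cite{LRS} and invariant under the usual cubic NLS \cite{B2}. Its formal density is the cutoff times $\exp(-\sigma^{-2}\int(|u|^2+N^{-2}|u_x|^2+\lambda N^{-2}|u|^4))$. It is invariant under constant phase rotations, hence also under $u\mapsto e^{4i\lambda t\|u\|_2^2}u$. Letting $R\to\infty$, we see that $\mathcal S_t$ preserves $e^{-\lambda V}d\mu_N$. Consequently, for Borel sets $E$ and $a>0$,
\begin{equation}\label{qi}
\mu_N\{u:\mathcal S_tu\in E,\ |V(\mathcal S_tu)-V(u)|\le a\}\le e^a\mu_N(E).
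\end{equation}

\begin{lemma}\label{inv}
There are events $\Omega_N$, invariant under translations of $\zeta$, such that $\PP(\Omega_N)\to1$ and
\[
\PP(\Omega_N\cap\{u_N(t)\in E\})\le e^{3N^{-1/4}}\mu_N(E)
\]
for all Borel sets $E$ and all $|t|\le N$. In particular, the total variation distance between $\mu_N$ and the law of $u_N(t)$ tends to $0$.
\end{lemma}
\begin{proof}
Under $\mu_N$, Wick's formula gives $\operatorname{Var}V\lesssim N^{-4}C_N(0)^3\int_\T C_N\lesssim N^{-1}$. Also $\E\|u\|_{H^{1/3}}^2\lesssim N^{5/3}$. By hypercontractivity the set
\[
\mathcal B=\{u:|V(u)-\E V|\le N^{-1/4},\ \|u\|_{H^{1/3}}\le N\}
\]
satisfies $\mu_N(\mathcal B^c)=O(N^{-\infty})$.

Let $u\in\mathcal B$. During the local existence time, $\mathcal S_tu$ is $O(N)$ in $H^{1/3}$ and its time derivative is $O(N^3)$ in $H^{-2}$. Interpolation and the embedding $H^{1/4}\hookrightarrow L^4$ give $\|\mathcal S_tu-u\|_4\lesssim N^3|t|^{1/28}$. So there is a constant $c_0$ such that $|V(\mathcal S_tu)-V(u)|\le N^{-1/4}$ for $|t|\le\tau:=N^{-c_0}$.

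Let $\Omega_N$ be the event that $u_N(j\tau)\in\mathcal B$ for all integers $|j|\le N/\tau$. Suppose that $j$ is an index of least modulus for which this fails. Then $|V(u_N(j\tau))-V(\zeta_N)|\le3N^{-1/4}$. Hence \eqref{qi} gives $\PP(\Omega_N^c)\lesssim N\tau^{-1}\mu_N(\mathcal B^c)\to0$. On $\Omega_N$ we have $|V(u_N(t))-V(\zeta_N)|\le3N^{-1/4}$ for all $|t|\le N$, and we apply \eqref{qi} once more.
\end{proof}

\section{first estimates for the propagator}\label{first}

Fix $0\le\chi\in C_c^\infty(0,1)$ with $\int\chi=1$. Given $z\in\C$ and $y\in\R$, put
\[
L=1+\lceil|z|\rceil,\qquad I=[y,y+1/L],\qquad \chi_I(x)=L\chi(L(x-y)).
\]
For a solution $\psi$ of \eqref{zs} we write $J=u\bar\psi_1\psi_2$.

\begin{lemma}\label{short}
There is a functional $Z=Z(y,z;u)\ge1$ such that every solution of \eqref{zs} and every $w\in C^1(I)$ satisfy
\[
Z^{-1}|\psi(y)|^2\le\int\chi_I|\psi|^2\le Z|\psi(y)|^2,\qquad\Big|\int_IwJ\Big|\le Z\big(\|w\|_\infty+L^{-1}\|w'\|_\infty\big)|\psi(y)|^2 .
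\]
It is continuous in $u\in L^2$. Uniformly in $y$ and $z$, it is bounded on bounded subsets of $L^2$ and satisfies $\|Z\|_{L^p(\mu_N)}\lesssim1$.
\end{lemma}
\begin{proof}
Write $T=T(\cdot,y)$ and $\mathcal J_{ab}(x)=\int_y^xu\,\overline{T_{1a}}\,T_{2b}$. Take
\[
Z=1+\int\chi_I\|T\|^2+\sum_{a,b}\Big(|\mathcal J_{ab}(y+1/L)|+L\int_I|\mathcal J_{ab}|\Big).
\]
The upper bound for $\int\chi_I|\psi|^2$ is clear. The lower bound follows from $|\psi(y)|\le\int\chi_I\|T\||\psi|$ and Cauchy--Schwarz. The estimate for $J$ is an integration by parts. Since $|z||I|\le1$, the remaining claims follow from the series for $T$ and Lemma \ref{iter}.
\end{proof}

For smooth $u$, equation \eqref{nls} is the compatibility condition between \eqref{zs} and
\begin{equation}\label{time}
\psi_t=i\begin{pmatrix}\beta&zu+u_x\\ zv-v_x&-\beta\end{pmatrix}\psi,\qquad \beta=\frac{z^2}2-uv+2\int_\T uv .
\end{equation}
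Let $\Psi_x(t,t_0;z)$ be the propagator of \eqref{time} from time $t_0$ to time $t$ at the point $x$. A \emph{joint solution} is a function $\psi(t,x)=\Psi_x(t,t_0;z)\psi(t_0,x)$ such that $\psi(t_0,\cdot)$ solves \eqref{zs} with potential $u(t_0)$.

\begin{lemma}\label{lax}
The definition of $\Psi_x(t,t_0;z)$ extends to all $L^2$ solutions $u$ of \eqref{nls}. It is continuous in $(t,x)$ and has the following properties.

(a) It is entire in $z$ and $1$-periodic in $x$, it has determinant $1$, and $\Psi(-\bar z)=S\overline{\Psi(z)}S^{-1}$. Moreover
\begin{equation}\label{conj}
T(y,x;z;u(t))=\Psi_y(t,t_0;z)\,T(y,x;z;u(t_0))\,\Psi_x(t,t_0;z)^{-1}.
\end{equation}

(b) Joint solutions satisfy, in the sense of distributions,
\begin{equation}\label{cons}
\begin{aligned}
\partial_t|\psi_1|^2&=-2\kappa\xi|\psi_1|^2-2\Im\big(J_x+(\kappa+2i\xi)J\big),\\
\partial_t|\psi_2|^2&=2\kappa\xi|\psi_2|^2-2\lambda\Im\big(J_x+(-\kappa+2i\xi)J\big).
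\end{aligned}
\end{equation}

(c) With $Z(t)=Z(y,z;u(t))$,
\begin{equation}\label{growth}
\log\|\Psi_y(t,t_0;z)\|\le\log Z(t_0)+\log Z(t)+C\langle z\rangle^2\Big|\int_{t_0}^tZ(\tau)^2d\tau\Big|.
\end{equation}

(d) For large real $z$, $\M_x(z;u(t_0))$ has an eigenvector $(1,m)^\top$ with eigenvalue $e^k$ such that, as $z\to+\infty$, $k-z/2\to0$ and the first entry of $e^{-2ik^2(t-t_0)}\Psi_x(t,t_0;z)(1,m)^\top$ tends to $1$.
\end{lemma}
\begin{proof}
Assume first that $u$ is smooth. The matrices in \eqref{zs} and \eqref{time} are traceless and have the symmetry stated in (a). So (a) follows from compatibility.

By \eqref{zs},
\[
J_x=u_x\bar\psi_1\psi_2-i\xi J+|u|^2(|\psi_2|^2+\lambda|\psi_1|^2).
\]
The last term is real, so $\Im(u_x\bar\psi_1\psi_2)=\Im(J_x+i\xi J)$. Together with \eqref{time} and $\Im\beta=\kappa\xi$ this gives (b).

For (c) let $\mathcal E(t)=\int\chi_I|\psi|^2$. By \eqref{cons} and Lemma \ref{short},
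\[
|\mathcal E'|\lesssim L^2Z|\psi(t,y)|^2\le L^2Z^2\mathcal E .
\]
Gronwall's inequality and the comparison between $\mathcal E$ and $|\psi(t,y)|^2$ give \eqref{growth}.

For (d) let $z$ be real and large in terms of $\|u\|_2$. The operator $(\partial_x+z)^{-1}$ maps $L^2(\T)$ to $C(\T)$ with norm $O(z^{-1/2})$. By the contraction principle, the Riccati equation $m_x=v-zm-um^2$ has a periodic solution with $\|m\|_\infty\lesssim z^{-1/2}\|u\|_2$, which depends continuously on $u\in L^2$. Put
\[
\rho=um,\qquad A=\int_\T\rho,\qquad k=z/2+A,
\]
and let $\varphi$ be the periodic primitive of $\rho-A$ with mean zero. Then $e^{kx+\varphi}(1,m)^\top$ solves \eqref{zs}. So $(1,m(x))^\top$ is an eigenvector of $\M_x$ for the simple eigenvalue $e^k$, and $k$ is constant in time by \eqref{conj}.

The corresponding joint solution has $\psi_2=m\psi_1$ at all times. Since $u_xm=\rho_x-uv+z\rho+\rho^2$, equation \eqref{time} gives
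\[
\partial_t\log\psi_1=i\Big(\frac{z^2}2-2uv+2\int_\T uv+2z\rho+\rho_x+\rho^2\Big).
\]
The terms with $uv$ have total mean zero; this is where the renormalisation in \eqref{nls} is used. The mean of the right side is therefore $2ik^2+i(\int_\T\rho^2-2A^2)$. It follows that
\begin{equation}\label{explicit}
\Psi_x(t,t_0;z)\binom1{m(t_0,x)}=e^{2ik^2(t-t_0)}D\binom1{m(t,x)},
\end{equation}
where
\[
\log D=\varphi(t,x)-\varphi(t_0,x)+i\int_{t_0}^t\Big(\int_\T\rho^2-2A^2\Big)d\tau .
\]
As $\|\rho\|_2\lesssim z^{-1/2}\|u\|_2^2$, this proves (d).

Now approximate an $L^2$ solution by smooth solutions in $C([-t_*,t_*],L^2)$. For large real $z$, the matrix $\Psi_x$ is determined by \eqref{explicit}, by $\det\Psi_x=1$, and by the fact that it maps the other eigenspace at time $t_0$ to the other eigenspace at time $t$. Hence the propagators converge for such $z$, and the limit is continuous in $(t,x)$. By \eqref{growth} they are bounded locally in $z$, uniformly in $(t,x)$. Vitali's theorem gives convergence and continuity for all $z$. Properties (a)--(c) and formula \eqref{explicit} pass to the limit.
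\end{proof}

The rate in (d) depends on $\|u\|_2$, which diverges along our sequence. The next section removes this dependence.

\section{Floquet solutions and the averaging step}\label{floq}

Throughout this section $\kappa=\Re z$ is larger than a constant depending on $\sigma$. We start with the lowest order versions of the objects in the previous proof:
\[
m^\circ=(\partial_x+z)^{-1}v,\qquad\rho^\circ=um^\circ,\qquad A^\circ=\int_\T\rho^\circ,\qquad\phi(x)=\int_0^x(\rho^\circ-A^\circ).
\]
Under $\mu_N$ the mean of $\rho^\circ(x)$ is
\[
\alpha_N(z)=\lambda\int_0^\infty e^{-zy}C_N(y)\,dy .
\]
This function is holomorphic and uniformly bounded, and
\begin{equation}\label{alpha}
\lim_{z\to+\infty}\alpha_N(z)=0,\qquad\lim_{N\to\infty}\alpha_N(z)=\frac{\lambda\sigma^2}2\coth\frac z2 .
\end{equation}
We have
\begin{equation}\label{rhohat}
\widehat{\rho^\circ}(l)=\lambda\sum_n\frac{\hat v(n)\overline{\hat v(n-l)}}{z+in},\qquad\sum_n|z+in|^{-2}\lesssim\kappa^{-1}.
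\end{equation}
Hence $\int_\T w\rho^\circ$ has variance $O(\kappa^{-1}\|w\|_2^2)$ for deterministic $w$. In particular,
\begin{equation}\label{var}
\|A^\circ-\alpha_N\|_{L^p(\mu_N)}\lesssim\kappa^{-1/2},\qquad\|\phi(x)-\phi(y)\|_{L^p(\mu_N)}\lesssim\kappa^{-1/2}|x-y|^{1/2}.
\end{equation}

We call $u\in L^2$ \emph{regular at $z$} if $\M_0(z;u)$ has an eigenvalue $e^k$ such that $A:=k-z/2$ satisfies $|A-\alpha_N(z)|<1$. In that case $\Re k>0$, the eigenvalue is simple and $k$ is unique. Both $k$ and the spectral projection $P$ are holomorphic on the open set of such $z$. By \eqref{conj}, regularity at $z$ and the value of $k$ are preserved by the flow.

If $u$ is regular at $z$, then \eqref{zs} has a nonzero solution $e^{kx}(f,b)^\top$ with $f,b$ periodic. It is unique up to a constant factor, and
\begin{equation}\label{fb}
f'=-Af+ub,\qquad b'=vf-(z+A)b .
\end{equation}
Pairing these equations with $f$ and $b$ gives $\Re(z+A)\|b\|_2^2=\lambda\Re A\,\|f\|_2^2$. Hence $\|b\|_2\le\|f\|_2$. We define
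\[
Y=\frac{\Im\int_\T\bar ff'}{\|f\|_2^2},\qquad X(z;u)=2\Re(z+A)\,Y-\Im(A^2),
\]
and we set $X(z;u)=0$ if $u$ is not regular at $z$.

The next identity takes the place of differentiation by parts. It expresses the growth of a Floquet solution without the singular term $\int\rho^2$ that appears in \eqref{explicit}.

\begin{lemma}\label{dbp}
Let $u$ be an $L^2$ solution which is regular at $z$, and let $\psi=e^{kx+2ik^2t}(f,b)^\top$ be a nonzero joint solution with $f,b$ periodic in $x$. Then
\[
\log\|f(t)\|_2-\log\|f(t_0)\|_2=-\int_{t_0}^tX(z;u(\tau))\,d\tau .
\]
\end{lemma}
\begin{proof}
Divide the first identity in \eqref{cons} by $|e^{kx+2ik^2t}|^2$ and integrate over $\T$. This gives
\[
\frac d{dt}\|f\|_2^2=\Im(4k^2-z^2)\|f\|_2^2-2\Im\Big((2\Re k+\kappa+2i\xi)\int_\T u\bar fb\Big).
\]
By \eqref{fb}, $\int_\T u\bar fb=(A+iY)\|f\|_2^2$. Also $4k^2-z^2=4zA+4A^2$ and $2\Re k+\kappa=2\Re(z+A)$. The right side therefore equals $-2X\|f\|_2^2$.
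\end{proof}

The leading part of $X$ will be the quartic polynomial
\[
X^\circ(z;u)=2\kappa\Im\int_\T\bar\phi\phi'-\Im\big((A^\circ)^2\big).
\]
It is of size one, but its values at distant points $z$ are almost uncorrelated. Put
\[
\Gamma(z,z')=\sum_n\frac{(\Re z\,\Re z')^{1/2}}{|z+in||z'+in|}.
\]
By Cauchy--Schwarz, $\Gamma\lesssim1$. Comparison with an integral gives
\begin{equation}\label{gam}
\Gamma(z,z')\lesssim(1+|z-z'|/\eta)^{-2/3}\qquad\text{if }\Re z=\Re z'=\eta\ge1 .
\end{equation}

\begin{lemma}\label{quartic}
Let $\eta\ge1$, and let $\omega$ be a compactly supported probability measure on $\{\Re z\ge\eta\}$. Then
\[
\Big\|\int X^\circ\,d\omega\Big\|_{L^p(\mu_N)}\lesssim\eta^{-1}+\Big(\iint\Gamma(z,z')^2d\omega(z)d\omega(z')\Big)^{1/2}.
\]
In particular, $\|X^\circ(z;\cdot)\|_{L^p(\mu_N)}\lesssim1$.
\end{lemma}
\begin{proof}
We have $\Im\int\bar\phi\phi'=\sum_{l\ne0}l^{-1}|\widehat{\rho^\circ}(l)|^2$. Insert \eqref{rhohat} and expand the square as a sum over $n,n'$. All series converge absolutely for $u\in L^2$. The terms with $n=n'$ contribute
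\[
2\kappa\sum_{l\ne0}\sum_n\frac{|\hat v(n)|^2|\hat v(n-l)|^2}{l\,|z+in|^2}
\]
to $X^\circ$. This is exactly the imaginary part of the off-diagonal terms in $(A^\circ)^2$, as one sees by symmetry from
\[
\frac1{(z+in)(z+i(n-l))}=\frac il\Big(\frac1{z+in}-\frac1{z+i(n-l)}\Big).
\]
The two contributions cancel, and we are left with
\[
X^\circ=\sum_{l\ne0}\sum_{n\ne n'}\frac{2\kappa\,\hat v(n)\hat v(n'-l)\overline{\hat v(n-l)\hat v(n')}}{l\,(z+in)(\bar z-in')}-\Im\sum_n\frac{|\hat v(n)|^4}{(z+in)^2}.
\]
The last sum is $O(\eta^{-1})$ in $L^p(\mu_N)$.

In the first sum no conjugated index equals an unconjugated one. Distinct monomials of this kind are orthogonal, and each arises from at most four triples $(l,n,n')$. So the squared $L^2(\mu_N)$ norm of the $\omega$-average of the first sum is at most a constant times
\[
\sum_{l\ne0}l^{-2}\sum_{n,n'}\Big(\int\frac{\Re z\,d\omega(z)}{|z+in||z+in'|}\Big)^2\lesssim\iint\Gamma^2\,d\omega\,d\omega .
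\]
Hypercontractivity completes the proof.
\end{proof}

Next we compare $X$ with $X^\circ$. For a large integer $K$ let
\[
\mathcal Q_K=\{z:K\le\kappa\le K+1,\ |\xi|\le K^5\}.
\]

\begin{lemma}\label{expand}
There are Borel sets $\mathcal G_K\subset L^2(\T)$, depending on $N$, with $\mu_N(\mathcal G_K^c)=O(K^{-\infty})$ and the following property. Every $u\in\mathcal G_K$ is regular at every $z\in\mathcal Q_K$, with $f(0)\ne0$ and
\begin{equation}\label{good}
|A-\alpha_N|+\|P-P_\infty\|+\Big|\log\frac{\|f\|_2}{|f(0)|}\Big|\le K^{-1/3}.
\end{equation}
Moreover $\|X-X^\circ\|_{L^p(\mu_N)}\lesssim K^{-1/3}$ for $z\in\mathcal Q_K$.
\end{lemma}
\begin{proof}
Put $x_j=j/K$ and $I_j=[x_j,x_{j+1}]$. Let $W$ be a random quantity depending on $z\in\mathcal Q_K$ and on at most two grid indices. We write $W\prec K^{-a}$, or $W=O_\prec(K^{-a})$, if for every $\epsilon>0$ we have $\sup|W|\le K^{-a+\epsilon}$ outside a set of $\mu_N$-measure $O(K^{-\infty})$. The supremum is over $z$ and the indices.

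Suppose that $W$ and its first derivatives in $\kappa,\xi$ are $O(K^{-a})$ in every $L^p(\mu_N)$. Sobolev's inequality on the unit squares that make up $\mathcal Q_K$ gives $\|\sup|W|\|_{L^p}\lesssim K^{-a+7/p}$ for $p>2$. Hence $W\prec K^{-a}$. This applies to the bounds in \eqref{var} and to all the iterated integrals below, because differentiation in $\kappa$ or $\xi$ does not worsen the bounds on their kernels.

\emph{Step 1: the eigenvectors.} For $x\in I_j$ let $F(x)=e^{-z(x-x_j)/2}T(x,x_j)$, with Picard terms $F^{(l)}$. Then
\begin{equation}\label{F}
F'=\begin{pmatrix}0&u\\ v&-z\end{pmatrix}F .
\end{equation}
As $\kappa>0$, all kernels in $F^{(l)}$ are bounded by $1$, whatever the size of $\xi$. By Lemma \ref{iter}, $\sum_{l\ge l_0}F^{(l)}(x_{j+1})\prec K^{-l_0/2}$. Thus the matrix $F^j=F(x_{j+1})$ satisfies
\[
F^j_{11}-1\prec K^{-1},\qquad F^j_{22}-e^{-z/K}\prec K^{-1},\qquad F^j_{12},F^j_{21}\prec K^{-1/2}.
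\]
Since $|e^{-z/K}|\le e^{-1}$, outside an exceptional set the maps
\[
m\mapsto\frac{F^j_{21}+F^j_{22}m}{F^j_{11}+F^j_{12}m}
\]
send the closed unit disc to itself with Lipschitz constant at most $\frac12$. They therefore have a periodic orbit $m_0,m_1,\dots,m_K=m_0$, and $m_j\prec K^{-1/2}$. It follows that
\[
m_{j+1}=e^{-z/K}m_j+F_{21}^{(1)}(x_{j+1})+O_\prec(K^{-3/2}).
\]
The values $m^\circ(x_j)$ satisfy the same recursion without an error. Hence
\begin{equation}\label{mm}
m_j-m^\circ(x_j)\prec K^{-3/2}.
\end{equation}

The vector $(1,m_0)^\top$ is an eigenvector of $\M_0=e^{z/2}F^{K-1}\cdots F^0$. The same argument for the transposed matrices gives a left eigenvector $(1,m_*)$ with $m_*\prec K^{-1/2}$. The two belong to the same eigenvalue because $1+m_0m_*\neq0$.

\emph{Step 2: the eigenvalue and the grid values of $f$.} On $I_j$ we have
\begin{equation}\label{cell}
\int_{x_j}^x\rho^\circ=F_{11}^{(2)}(x)+m^\circ(x_j)F_{12}^{(1)}(x).
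\end{equation}
So $\int_{I_j}\rho^\circ\prec K^{-1}$. By \eqref{mm}, the number $a_j=F^j_{11}+F^j_{12}m_j$ satisfies $\log a_j=\int_{I_j}\rho^\circ+O_\prec(K^{-2})$. The eigenvalue found in Step 1 is $e^{z/2+A}$, where
\begin{equation}\label{AA}
A=\sum_j\log a_j=A^\circ+O_\prec(K^{-1})=\alpha_N+O_\prec(K^{-1/2}).
\end{equation}
Hence $u$ is regular at $z$, $A$ is bounded, and $P-P_\infty\prec K^{-1/2}$.

Normalise $f(0)=1$, and put $f_j=f(x_j)$ and $\phi_j=\phi(x_j)$. Then $f_{j+1}=e^{-A/K}a_jf_j$. Consequently
\[
f_j=\exp(\phi_j+d_j),\qquad d_0=d_K=0,\qquad d_{j+1}-d_j\prec K^{-2}.
\]
For a sequence $c=(c_j)_{j=0}^K$ let $[c]=\max_{i\ne j}|c_i-c_j|/|x_i-x_j|^{1/2}$. We have $[d]\prec K^{-1}$, and $[\phi]\prec K^{-1/2}$ by \eqref{var}. Expanding the exponential, we obtain
\begin{equation}\label{fj}
f_j=1+\phi_j+\theta_j,\qquad\theta_0=\theta_K=0,\qquad[\theta]\prec K^{-1}.
\end{equation}

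For sequences $c,c'$ that vanish at $0$ and $K$ we have Young's estimate
\[
\Big|\sum_j\bar c_j(c'_{j+1}-c'_j)\Big|\lesssim[c][c']\log K .
\]
To see it, bisect the index interval repeatedly. Splitting $[i,j]$ at $l$ changes the Riemann sum by $\overline{(c_l-c_i)}(c_j'-c_l')$, which is at most $[c][c'](x_j-x_i)$ in modulus. So each of the $O(\log K)$ generations contributes at most $[c][c']$. With \eqref{fj} we get
\begin{equation}\label{polygon}
\sum_j\bar f_j(f_{j+1}-f_j)=\sum_j\bar\phi_j(\phi_{j+1}-\phi_j)+O_\prec(K^{-3/2}),
\end{equation}
and the sum on the right is $O_\prec(K^{-1})$.

\emph{Step 3: inside one interval.} On $I_j$ we have $f=f_jg$, where
\[
g(x)=e^{-A(x-x_j)}\big(F_{11}(x)+m_jF_{12}(x)\big).
\]
We claim that
\begin{equation}\label{inside}
K\int_{I_j}|g-1|^2\prec K^{-2},\qquad\int_{I_j}\overline{(g-1)}\,g'=\int_{I_j}\overline{(\phi-\phi_j)}\,\phi'+O_\prec(K^{-3}),
\end{equation}
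and that the last integral is $O_\prec(K^{-2})$.

Expand the exponential and $F$ in their series. Give weight $1$ to each factor $u,\bar u,m_j,\bar m_j$, and weight $2$ to each factor $A,\bar A$. Every term of $g-1$ has even weight at least $2$. The terms of weight $2$ add up to
\[
h=F_{11}^{(2)}+m_jF_{12}^{(1)}-A(x-x_j).
\]
By \eqref{F}, differentiating the first row of $F$ produces no factor $z$. Consider, in $\int_{I_j}\overline{(g-1)}g'$, the part of order $l$ in $u,\bar u$ of the coefficient of $A^\nu\bar A^{\nu'}m_j^e\bar m_j^{e'}$, where $e,e'\in\{0,1\}$. It is a sum of iterated integrals with deterministic kernels. By Lemma \ref{iter} its $L^p$ norm is at most
\[
\frac{1+\nu}{\nu!\,\nu'!}\,K^{-\nu-\nu'}\,\frac{(C_p/K)^{l/2}}{\sqrt{l!}} .
\]
We take the suprema of these coefficients over $z$ and $j$ and sum them. Only afterwards do we insert $|A|\lesssim1$ and $m_j\prec K^{-1/2}$, so no independence is needed.

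The terms of weight at least $6$ contribute $O_\prec(K^{-3})$. Those of weight $4$ give $\int_{I_j}\bar hh'\prec K^{-2}$. In the latter we may replace $(A,m_j)$ by $(A^\circ,m^\circ(x_j))$ at a cost of $O_\prec(K^{-3})$, by \eqref{mm} and \eqref{AA}. By \eqref{cell} this turns $h$ into $\phi-\phi_j$. The same expansion applies to $K\int_{I_j}|g-1|^2$, all of whose terms have weight at least $4$. This proves the claim.

\emph{Step 4: conclusion.} By \eqref{fj} and \eqref{inside}, $\|f\|_2=1+O_\prec(K^{-1/2})$. This completes the proof of \eqref{good}. We also have
\[
\int_{I_j}\bar ff'=\bar f_j(f_{j+1}-f_j)+|f_j|^2\int_{I_j}\overline{(g-1)}\,g' .
\]
Sum in $j$, and use \eqref{polygon}, \eqref{inside} and $|f_j|^2-1\prec K^{-1/2}$. We find
\[
\int_\T\bar ff'=\int_\T\bar\phi\phi'+O_\prec(K^{-3/2}),\qquad\int_\T\bar\phi\phi'\prec K^{-1}.
\]
Together with \eqref{AA} this gives $X-X^\circ\prec K^{-1/2}$.

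To pass to moments we need a crude bound on the exceptional set. Let $u$ be regular at $z$, and divide $[0,1]$ into $L=1+\lceil|z|\rceil$ equal intervals $I$. Lemma \ref{short} with $w=e^{-2x\Re k}$ gives
\[
\Big|\int_Iu\bar fb\Big|\lesssim LZ^2\int_I(|f|^2+|b|^2).
\]
Recall that $\|b\|_2\le\|f\|_2$ and $\int_\T u\bar fb=(A+iY)\|f\|_2^2$. It follows that $|X|\lesssim L^2\max_IZ^2$, and so $\|X\|_{L^{2p}(\mu_N)}\lesssim L^3\lesssim K^{15}$. The moments of $X^\circ$ are bounded by Lemma \ref{quartic}. Cauchy--Schwarz on the exceptional set finishes the proof.
\end{proof}

We can now prove the main estimate. From here on $\Psi^N$ denotes the propagator of $u_N$.

\begin{proposition}\label{main}
Let $0<\gamma<1$, $x\in\R$ and $|t|,|t_0|\le t_*$. Write $\Psi=\Psi_x^N(t,t_0;z)$. On $\Omega_N$, outside an event of probability $O(r^{-\infty})$, the following holds for all $z\in\Sigma_\gamma$ with $|z|\ge r$. The matrix $\M_x(z;u_N(t_0))$ has a simple eigenvalue $e^k$, with spectral projection $P$, such that
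\begin{equation}\label{asym}
\Big|k-\frac z2-\alpha_N\Big|+\|P-P_\infty\|+\|\Psi P\Psi^{-1}-P_\infty\|+\|e^{-2ik^2(t-t_0)}\Psi P-P_\infty\|\le|z|^{-1/8}.
\end{equation}
The probability bound is uniform in $N,x,t,t_0$.
\end{proposition}
\begin{proof}
By translation invariance we may take $x=0$. Let $r$ be large and put $\eta=r^{1/2}$. Let $E_r\subset\Omega_N$ be the event on which both $u_N(t_0)$ and $u_N(t)$ belong to $\mathcal G_K$ for every $K\ge\lfloor\eta\rfloor$. By Lemmata \ref{inv} and \ref{expand}, $\PP(\Omega_N\setminus E_r)=O(r^{-\infty})$.

The spectral projection at time $t$ is $\Psi P\Psi^{-1}$. So on $E_r$ the first three terms of \eqref{asym} are $O(|z|^{-1/3})$ in the sector. For the last term take $f$ as in Lemma \ref{dbp} and set
\[
D(z)=\frac{f(t,0)}{f(t_0,0)}=e^{-2ik^2(t-t_0)}\frac{(\Psi P)_{11}}{P_{11}} .
\]
On $E_r$ this function is holomorphic and has no zeros in a neighbourhood of $\bigcup_{K\ge\lfloor\eta\rfloor}\mathcal Q_K$. Moreover $e^{-2ik^2(t-t_0)}\Psi P=D\,(P_\infty+O(\kappa^{-1/3}))$. It remains to show that $D$ is close to $1$.

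That union contains the closure of the half-disc
\[
H=\{z:\Re z>\eta,\ |z-\eta|<r^2\}.
\]
By Lemma \ref{dbp}, and by \eqref{good} at the two times $t_0$ and $t$,
\begin{equation}\label{logD}
\log|D(z)|=-\int_{t_0}^tX(z;u_N(\tau))\,d\tau+O(\eta^{-1/3}),\qquad z\in\overline H .
\end{equation}
We do not need $u_N(\tau)\in\mathcal G_K$ at intermediate times, since regularity at $z$ is conserved.

Let $z_0$ belong to $W_r=\Sigma_{\gamma/2}\cap\{r/2\le|z|\le3r\}\subset H$, and let $\omega$ be the harmonic measure of $\partial H$ seen from $z_0$. On the diameter, $\omega$ is dominated by the Poisson kernel of the half-plane $\Re z>\eta$, so its density is $O(1/r)$. The arc has measure $O(|z_0-\eta|/r^2)=O(1/r)$. By \eqref{gam}, $\iint\Gamma^2d\omega\,d\omega\lesssim\eta/r$. Lemmata \ref{quartic} and \ref{expand} now yield
\[
\Big\|\int X\,d\omega\Big\|_{L^p(\mu_N)}\lesssim\eta^{-1/3}+(\eta/r)^{1/2}\lesssim r^{-1/6}.
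\]
Since $\log|D|$ is harmonic, its value at $z_0$ is the $\omega$-average of \eqref{logD}. Minkowski's inequality in $\tau$ and Lemma \ref{inv} give
\[
\big\|\mathbf 1_{E_r}\log|D(z_0)|\big\|_{L^p(\PP)}\lesssim r^{-1/6},\qquad z_0\in W_r .
\]

The interior gradient estimate for harmonic functions shows that
\[
\sup_{z\in\Sigma_\gamma,\ r\le|z|\le2r}\Big|\frac{D'(z)}{D(z)}\Big|\lesssim r^{-3}\iint_{W_r}\big|\log|D|\big| .
\]
By Chebyshev's inequality the left side is at most $r^{-8/7}$ outside a subset of $E_r$ of probability $O(r^{-\infty})$. Apply this with $r,2r,4r,\dots$ in place of $r$. Outside a subset of $\Omega_N$ of probability $O(r^{-\infty})$ we obtain $|D'/D|\lesssim|z|^{-8/7}$ on $\Sigma_\gamma\cap\{|z|\ge r\}$.

For fixed $N$ and large real $z$, the first limit in \eqref{alpha} shows that $k$ is the exponent of Lemma \ref{lax}(d). So $D(z)\to1$ as $z\to+\infty$. Integrating $D'/D$ from $+\infty$ along the real axis and then along a circular arc, we get $|D(z)-1|\lesssim|z|^{-1/7}$ in the sector. This proves \eqref{asym}.
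\end{proof}

\section{existence of the invariant flow}\label{exist}

Let $e_1,e_2$ be the standard basis of $\C^2$. We use the following observation twice, for small $\delta$.

\smallskip
\noindent$(*)$ \emph{Suppose that $G\in SL_2(\C)$ maps a vector $e_1+O(\delta)$ to a vector $e_1+O(\delta)$, and a vector $e_2+O(\delta)$ to a multiple of a vector $e_2+O(\delta)$. Then $G=\mathrm{Id}+O(\delta)$.}
\smallskip

\noindent Indeed, the determinant forces the multiple to be $1+O(\delta)$.

\begin{lemma}\label{liou}
An admissible function has at most one $t$-propagator.
\end{lemma}
\begin{proof}
Let $\Psi$ and $\tilde\Psi$ be two of them. Then $G=\tilde\Psi\Psi^{-1}$ is entire, of finite order, and has determinant $1$. It maps $e^{-2ik^2t}\Psi Pe_1$ to $e^{-2ik^2t}\tilde\Psi Pe_1$, and both vectors tend to $e_1$ in sectors. It also maps the kernel of $\Psi P\Psi^{-1}$ to that of $\tilde\Psi P\tilde\Psi^{-1}$, and both kernels are spanned by vectors that tend to $e_2$. By $(*)$, $G\to\mathrm{Id}$ in sectors. By symmetry the same holds in the reflections of these sectors across the imaginary axis.

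For small $\gamma$ the two remaining sectors have arbitrarily small opening. Since $G$ has finite order, the Phragm\'en--Lindel\"of theorem shows that it is bounded in them too. Hence $G=\mathrm{Id}$ by Liouville's theorem.
\end{proof}

\begin{proposition}\label{conv}
Fix $x,t\in\R$. Almost surely $\M_x(\cdot\,;\zeta)$ is admissible and has a $t$-propagator $\Psi_x$. Moreover $\Psi^N_x(t,0;\cdot)\to\Psi_x$ in probability, locally uniformly on $\C$.
\end{proposition}
\begin{proof}
Write $\Psi^N=\Psi_x^N(t,0;\cdot)$. By \eqref{growth} and Lemmata \ref{inv} and \ref{short},
\[
\E\,\mathbf 1_{\Omega_N}\log\|\Psi^N(z)\|\lesssim\langle z\rangle^2 .
\]
The function $\log\|\Psi^N\|$ is nonnegative and subharmonic. Its maximum on $|z|\le r$ is therefore at most three times its average on $|z|=2r$. Summing over dyadic $r$, we see that $\mathbf 1_{\Omega_N}\sup_z\langle z\rangle^{-3}\log\|\Psi^N(z)\|$ has bounded expectation.

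Let $\delta>0$. By this bound and Proposition \ref{main}, there are constants $C_\delta$ and $r_2,r_3,\dots$, independent of $N$, and events $\mathcal A_N\subset\Omega_N$ with $\PP(\Omega_N\setminus\mathcal A_N)\le\delta$, on which
\begin{itemize}
\item $\log\|\Psi^N(z)\|\le C_\delta\langle z\rangle^3$ for all $z$,
\item \eqref{asym} holds with $t_0=0$ on $\Sigma_{1/l}\cap\{|z|\ge r_l\}$ for every $l\ge2$.
\end{itemize}
By Lemma \ref{wz}, every subsequence has a further subsequence along which $\M_x(\cdot\,;\zeta_N)$ converges locally uniformly to $\M:=\M_x(\cdot\,;\zeta)$, almost surely. We work along such a subsequence.

Fix a sample point at which this convergence holds and infinitely many $\mathcal A_N$ occur. Along those indices the $\Psi^N$ form a normal family. Let $\Psi$ be a limit point. It has finite order, determinant $1$ and the required symmetry.

For large $z\in\Sigma_{1/l}$, the first term in \eqref{asym} keeps the eigenvalues $e^k$ away from the unit circle. Hence they and their projections converge. By \eqref{alpha} the exponents $k$ converge as well, to the logarithm within distance $1$ of $\frac z2+\frac{\lambda\sigma^2}2\coth\frac z2$. Passing to the limit in \eqref{asym}, we see that $\M$ is admissible and that $\Psi$ is a $t$-propagator for it. By Lemma \ref{liou} there is only one limit point.

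The event that infinitely many $\mathcal A_N$ occur has probability at least $1-\delta$, and $\delta$ is arbitrary. So the $t$-propagator $\Psi_x$ exists almost surely. It is measurable, being a limit along a measurably chosen subsequence. We have also shown that $\mathbf 1_{\mathcal A_N}(\Psi^N-\Psi_x)\to0$ locally uniformly, almost surely along our subsequence. Letting $\delta\to0$ gives convergence in probability.
\end{proof}

The same two estimates, \eqref{growth} and \eqref{asym}, give regularity in time.

\begin{lemma}\label{holder}
For $|t|,|t_0|\le t_*$ and every $p<\infty$,
\[
\big\|\mathbf 1_{\Omega_N}\big(\hat u_N(t,n)-\hat u_N(t_0,n)\big)\big\|_{L^p(\PP)}\lesssim\min\big(1,\langle n\rangle|t-t_0|^{1/400}\big).
\]
\end{lemma}
\begin{proof}
The bound by $1$ follows from Lemma \ref{inv}. For the other bound we may assume that $h=|t-t_0|$ is small. Put $r=h^{-1/3}$ and $\Psi=\Psi_x^N(t,t_0;\cdot)$. We work on $\Omega_N$ and discard events of probability $O(r^{-\infty})$.

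Average \eqref{growth} over the circle $|z|=r$. By Lemmata \ref{inv} and \ref{short}, the averages of $Z(t_0)$ and $Z(t)$ have bounded moments. The average of the last term is $O(r^2h)=O(1/r)$ in every $L^p$. By the inequalities of Jensen and Chebyshev, we may assume that the average of $\log\|\Psi\|$ is at most $\frac1{200}\log r$.

The arc in $\Sigma_{1/2}$ is one third of the circle. On it we may use \eqref{asym}, and $e^{2ik^2(t-t_0)}=1+O(1/r)$. So $(*)$ gives $\|\Psi-\mathrm{Id}\|\lesssim r^{-1/8}$ on this arc. Since $\log\|\Psi-\mathrm{Id}\|$ is subharmonic,
\[
\|\Psi(0)-\mathrm{Id}\|\lesssim r^{-\frac1{24}+\frac1{200}}\le h^{1/90}.
\]

Apply this at the points $x=j/L$, where $L=\lceil h^{-1/200}\rceil$. By \eqref{conj} and Lemmata \ref{iter} and \ref{inv}, the difference $R_{L,n}(u_N(t))-R_{L,n}(u_N(t_0))$ has $L^p$ norm $O(Lh^{1/90})=O(h^{1/200})$ on the remaining event. By \eqref{rec}, replacing $R_{L,n}$ by the Fourier coefficient costs $O(\langle n\rangle h^{1/400})$. On the discarded events we use Cauchy--Schwarz and the bound by $1$ in $L^{2p}$.
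\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Fix $t$. By \eqref{conj}, Lemma \ref{wz} and Proposition \ref{conv},
\begin{equation}\label{Tlim}
T(y,x;\cdot\,;u_N(t))\longrightarrow\Psi_y\,T(y,x;\cdot\,;\zeta)\,\Psi_x^{-1}
\end{equation}
in probability, for all $x\le y\le x+1$. Hence $R_{L,n}(u_N(t))$ converges in probability for every $L$ and $n$. By \eqref{rec} and Lemma \ref{inv}, $\hat u_N(t,n)$ is Cauchy in probability. Since $\E\,\mathbf 1_{\Omega_N}|\hat u_N(t,n)|^2\lesssim1$ and $s<-\frac12$, the sequence $u_N(t)$ is Cauchy in probability in $H^s$.

Choose $0<\vartheta<1$ with $s+\vartheta<-\frac12$. For $p\ge2$, Lemma \ref{holder} and Minkowski's inequality give
\[
\big\|\mathbf 1_{\Omega_N}\|u_N(t)-u_N(t_0)\|_{H^s}\big\|_{L^p(\PP)}\lesssim|t-t_0|^{\vartheta/400}.
\]
Take $p$ large. By Kolmogorov's criterion, a fixed H\"older seminorm of $\mathbf 1_{\Omega_N}u_N:[-t_*,t_*]\to H^s$ has bounded expectation. Together with convergence at each time, this shows that $u_N$ converges in probability in $C([-t_*,t_*],H^s)$ for every $t_*$. The limit is almost surely a Borel function of $\zeta$, and this defines $\Phi$. Clearly $\Phi_0\zeta=\zeta$.

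By Lemma \ref{inv}, the law of $u_N(t)$ differs from $\mu_N$ by $o(1)$ in total variation, and $\mu_N\to\mu$ weakly on $H^s$. Hence $\Phi_t\zeta$ has law $\mu$.

Finally, $u_N(t+t')=\mathcal S_tu_N(t')$. So the laws of $(u_N(t'),u_N(t+t'))$ and $(\zeta_N,u_N(t))$ also differ by $o(1)$ in total variation. In the limit, $(\Phi_{t'}\zeta,\Phi_{t+t'}\zeta)$ has the same law as $(\zeta,\Phi_t\zeta)$. This law is concentrated on the graph of $\Phi_t$, which proves the group property.
\end{proof}

\section{uniqueness}\label{uniq}

\begin{proof}[Proof of Theorem \ref{th2}]
Proposition \ref{conv} gives admissibility and the existence of $\Psi_x$, and Lemma \ref{liou} gives its uniqueness.

Fix $x\le y\le x+1$. By Lemma \ref{inv}, the laws of
\[
\big(u_N(t),T(y,x;\cdot\,;u_N(t))\big)\qquad\text{and}\qquad\big(\zeta_N,T(y,x;\cdot\,;\zeta_N)\big)
\]
differ by $o(1)$ in total variation. Pass to the limit using Theorem \ref{th1}, \eqref{Tlim} and Lemma \ref{wz}. We find that the pair $(\Phi_t\zeta,\Psi_yT(y,x;\cdot\,;\zeta)\Psi_x^{-1})$ has the same law as $(\zeta,T(y,x;\cdot\,;\zeta))$. It therefore lies almost surely on the graph of $u\mapsto T(y,x;\cdot\,;u)$. This is \eqref{link} for $w=\Phi_t\zeta$. Since $\Psi_1=\Psi_0$, the choice $x=0$, $y=1$ shows that the discriminant is conserved.

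Conversely, let $w$ have law $\mu$ and satisfy \eqref{link}. Then $R_{L,n}(w)=R_{L,n}(\Phi_t\zeta)$ almost surely, for all $L$ and $n$. Both $w$ and $\Phi_t\zeta$ have law $\mu$, so \eqref{rec} yields
\[
\big\|\hat w(n)-\widehat{\Phi_t\zeta}(n)\big\|_{L^2(\PP)}\lesssim\langle n\rangle L^{-1/2}.
\]
Letting $L\to\infty$, we conclude that $w=\Phi_t\zeta$ almost surely.
\end{proof}

\end{document}
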